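\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\top}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assump}{Assumption}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{\large\bf The Exact Cost of Confidentiality in Distributed $M$-Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Multi-center studies exchange gradients and local estimators because individual records must stay confidential. We determine how much efficiency is lost when confidentiality is a formal guarantee. Suppose that $m$ centers hold $n$ records each, and that everything they transmit must satisfy concentrated differential privacy with parameter $\mu$. When $n\to\infty$ or $\mu\to0$, the local minimax risk over all interactive protocols is
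\[
\{1+o(1)\}\,\min_\psi\Big\{\frac{\E\|\psi\|^2}{mn}+\frac{\omega(\psi)^2}{mn^2\mu^2}\Big\}.
\]
Here $\psi$ ranges over the influence functions of the target, and $\omega(\psi)$ measures the smallest ellipsoid containing the differences of its values. The lower bound holds in every regular parametric or semiparametric model. A Newton-like protocol attains it for $M$-estimation with bounded gradients, and for logistic and Poisson regression with an unknown design. Each parallel center sends one vector per round, the number of rounds depends only on the dimension, and $m$ is unrestricted. The efficiency of the global estimator is attainable if and only if $n\mu^2\to\infty$. Under Gaussian privacy accounting we also find the exact local power envelope and the optimal length of confidence intervals.
\end{abstract}

\section{Introduction}

When a study spans many hospitals or registries, pooling the records would give the most accurate inference, but pooling is often forbidden. Distributed inference asks how close one can come to the pooled analysis using only what the centers are allowed to release. Two restrictions are usually cited: messages must be short, and they must not expose individuals.

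The first restriction has been studied extensively. Averaging local $M$-estimators is efficient if the number of centers $m$ is small relative to the center-wise sample size $n$ (Zhang et al., 2013). Surrogate-loss methods relax this condition by collecting gradients over several rounds (Wang et al., 2017; Jordan et al., 2019; Fan et al., 2023). Yin (2022), our starting point, estimates the Fisher information by regressing gradients on $M$-estimators across centers. The resulting one-step estimators match the global $M$-estimator when $m=o(n^2)$.

These methods address the second restriction only through the form of their messages, and an exact gradient can still reveal a record. Differential privacy supplies a formal guarantee, and private Newton-type methods are available (Avella-Medina et al., 2023; Wang et al., 2024). What is missing is the benchmark. For private protocols there has been no counterpart of the inverse Fisher information against which a method can be declared efficient.

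The known results are of three kinds. If the privacy noise is asymptotically negligible, the classical bound is attainable (Smith, 2011; Avella-Medina, 2021). If it is not, optimal rates are known up to constant or logarithmic factors, for a single data holder (Canonne et al., 2019; Cai et al., 2021, 2023; McMillan et al., 2022) and for many centers (Lowy and Razaviyayn, 2023; Cai et al., 2024). Finally, for local privacy, where $n=1$, Duchi and Ruan (2024) identify the local risk up to constants, and Steinberger (2024) and Amorino and Gloter (2025) obtain exact constants for sequential mechanisms. To our knowledge, the exact constant was unknown when sampling error and privacy noise are comparable, even for a normal mean held at one center.

We find this constant. Theorem \ref{thm:lower} is a local asymptotic minimax bound that allows any number of rounds and messages of any length. Theorem \ref{thm:upper} attains it with a bounded number of gradient-type messages, for any $m$ and $n$. Theorem \ref{thm:ci} gives the corresponding bounds for tests and confidence intervals. The case $m=1$ is central differential privacy, for which the results also appear to be new.

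Several ingredients come from earlier work. Bounded influence functions are due to Huber (1964) and Hampel (1974), and were connected to privacy by Dwork and Lei (2009). Clamped likelihood ratios are rate-optimal in Canonne et al. (2019). The ellipsoid functional and the use of a Chapman--Robbins inequality appear in the study of unbiased private means by Nikolov and Tang (2024). Bounding the Fisher information of a transcript follows Barnes et al. (2020) and Cai et al. (2023, 2024). Ke et al. (2025) give a Cram\'er--Rao bound for a different privacy criterion, itself defined through Fisher information. Our main new step is Proposition \ref{pr:info}, which charges sampling error and privacy to orthogonal parts of one variance and so loses no constant.

We use the following notation. The Euclidean and operator norms are $\|\cdot\|$, and $\preceq$ is the semidefinite order. A standard normal variable is $Z$, with density $\phi$ and distribution function $\Phi$. We write $Qf=\int f\,dQ$ and $x_+=\max(x,0)$. The letter $C$ denotes constants that may change from line to line.

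\section{Motivation and Problem Set-Up}

Let $D=(X_1,\dots,X_N)$ be independent records with a common law $P$ on a standard Borel space $\mathcal X$. They are stored in centers $\mathcal M_1,\dots,\mathcal M_m$ with $n$ records each, so $N=mn$. The local center $\mathcal M_1$ coordinates the analysis. The law $P$ belongs to a model $\mathcal P$ with a parameter $\theta(P)$ in a compact convex set $\Theta\subset\R^d$. The target is $\vartheta(P)=A\theta(P)$ for a fixed $q\times d$ matrix $A$ of rank $q$.

A \emph{protocol} is a finite sequence of messages with values in standard Borel spaces, sent in a fixed order. Each message is a function of the sender's records, the sender's private random seed and the earlier messages. The transcript $\tau$ is public, and an estimator is any function of $\tau$. Let $Q_D$ be the law of $\tau$ given $D$. Two datasets are \emph{neighbors} if they differ in at most one record. A protocol is \emph{$\mu$-private} if, for all neighbors $D,D'$ and all $a>1$,
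\begin{equation}\label{eq:zcdp}
\int (dQ_D/dQ_{D'})^a\,dQ_{D'}\le \exp\{a(a-1)\mu^2/2\}.
\end{equation}
This is $\mu^2/2$-zero-concentrated differential privacy (Bun and Steinke, 2016). It is implied by pure $\mu$-differential privacy.

We also use a stronger notion. A kernel $k$ is $\nu$-Gaussian private (Dong et al., 2022) if, for every function $0\le f\le1$, the number $\Phi^{-1}(kf)$ changes by at most $\nu$ between neighbors. Such a kernel satisfies \eqref{eq:zcdp} with $\nu$ in place of $\mu$. A protocol has \emph{Gaussian budget $\mu$} if two conditions hold:
\begin{enumerate}
\item each message is drawn from a $\nu$-Gaussian private kernel of the sender's records, where the kernel and $\nu$ may depend on earlier messages;
\item along every transcript, the values $\nu^2$ of each center sum to at most $\mu^2$.
\end{enumerate}
This is the accounting of Smith and Thakurta (2022). Multiplying the conditional likelihood ratios shows that it implies \eqref{eq:zcdp}.

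For $\psi:\mathcal X\to\R^q$, define the \emph{width} $\omega(\psi)$ by
\begin{equation}\label{eq:width}
\omega(\psi)^2=\min\big[\tr\Sigma:\ \{\psi(x)-\psi(x')\}\{\psi(x)-\psi(x')\}^\T\preceq\Sigma\ \text{ for all }x,x'\big],
\end{equation}
with $\omega(\psi)=\infty$ if $\psi$ is unbounded. For $q=1$ it is $\sup\psi-\inf\psi$. The width is a seminorm, and
\begin{equation}\label{eq:wfacts}
\tr\Var_P\psi\le\omega(\psi)^2/4,\qquad \sup\|\psi-P\psi\|\le\omega(\psi)\le2\sqrt q\,\sup\|\psi\|.
\end{equation}

Suppose that each center releases its sample mean of $\psi$ plus $N\{0,\Sigma/(n\mu)^2\}$ noise, where $\Sigma$ attains \eqref{eq:width}. This has Gaussian budget $\mu$. If $P\psi=0$, the average of the messages has mean squared norm
\[
\frac{\E\|\psi\|^2}{N}+\frac{\omega(\psi)^2}{mn^2\mu^2}=\frac{c_{\alpha_N}(\psi)}{N_*},\qquad
c_\alpha(\psi)=\alpha\E\|\psi\|^2+(1-\alpha)\omega(\psi)^2,
\]
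where
\[
\lambda=n\mu^2,\qquad \alpha_N=\frac{\lambda}{1+\lambda},\qquad N_*=\alpha_NN .
\]
We call $N_*$ the effective sample size, and use the convention $0\cdot\infty=0$. The question is whether a more elaborate protocol can do better than this simple release.

\subsection{The Information in a Private Transcript}

For $u:\mathcal X\to\R^q$ with $Pu=0$ and $P\|u\|^2<\infty$, let
\begin{equation}\label{eq:J}
J_\alpha(u;P)=\sup_{\psi\text{ bounded}}\big\{2P(\psi^\T u)-\alpha\tr\Var_P\psi-(1-\alpha)\omega(\psi)^2\big\}.
\end{equation}

\begin{prop}\label{pr:info}
There is an absolute constant $C_0$ such that every $\mu$-private protocol with $\mu\le1$ satisfies, for all $m,n,P$ and $u$,
\[
\E\Big\|\E\Big\{\sum_{j=1}^Nu(X_j)\,\Big|\,\tau\Big\}\Big\|^2\le(1+C_0\mu)\,N_*\,J_{\alpha_N}(u;P).
\]
\end{prop}

When $u$ is a score, the left side is the trace of the Fisher information in the transcript. The inequality is nonasymptotic, and $C_0$ does not depend on the dimension or on the number of rounds.

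\subsection{Decomposition of the Variance}

The score of the transcript is a sum of orthogonal contributions, one from each center. The variance of each contribution has two parts: the variance of its conditional mean given the data, and its expected conditional variance $\Gamma$. The first part is at least the variance of the H\'ajek projection $\sum_j\psi_j(X_j)$. The second part must hide every record, which forces $\omega(\psi_j)^2\le\mu^2(1+C_0\mu)\tr\Gamma$. Thus any protocol defines functions $\psi_j$, and it pays for their variance and their width just as the Gaussian release does.

\section{Main Results}

Fix $P_0\in\mathcal P$, with $\theta_0=\theta(P_0)$ interior to $\Theta$. Write $\E_0$ for expectation under $P_0$ and $J_\alpha(u)=J_\alpha(u;P_0)$. Let $\mathcal T$ be the space of scores at $P_0$ and $\wt\psi$ an influence function of $\vartheta$; Section \ref{sec:as} gives the definitions. The set of all influence functions is
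\[
\mathcal I=\{\psi\in L^2(P_0)^q:\ \E_0\psi=0,\ \E_0(\psi u)=\E_0(\wt\psi u)\text{ for all }u\in\mathcal T\}.
\]
The \emph{private efficiency bound} is
\begin{equation}\label{eq:R}
R_\alpha=\inf_{\psi\in\mathcal I}c_\alpha(\psi),
\end{equation}
where $\psi$ may be modified on $P_0$-null sets. This is a convex program, and $R_1$ is the classical efficiency bound.

Throughout, $d$ is fixed, while $m,n,\mu$ vary so that $N_*\to\infty$ and $\alpha_N\to\alpha\in[0,1]$. Let $\mathcal U_N$ be the set of $P\in\mathcal P$ within Hellinger distance $r_N$ of $P_0$, where $r_N\to0$ and $r_NN_*^{1/2}\to\infty$.

\subsection{The Efficiency Bound}

\begin{theorem}\label{thm:lower}
Let Assumption \ref{as:reg} hold, and suppose that $\mu\to0$ or $\alpha=1$. For all $\mu$-private protocols and all estimators,
\[
\liminf\ N_*\sup_{P\in\mathcal U_N}\E_P\|\wh\vartheta-\vartheta(P)\|^2\ge R_\alpha .
\]
For any sequence $\mu\le1$, the same holds with $(1+C_0\mu)N_*$ in place of $N_*$.
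\end{theorem}

The first statement covers every regime with $n\to\infty$, because $\alpha<1$ then forces $\mu\to0$. The estimators need not be unbiased or regular.

\subsection{A Newton-Like Protocol That Attains the Bound}

The protocol uses bounded estimating functions $g_1,g_2,\dots$, described in Assumption \ref{as:g}. We scale each of them so that it and its first two derivatives in $\theta$ have norm at most one. Put $\zeta=1/\log N_*$, $K=\lceil N_*^{1/4}\rceil$ and $\eta=N_*^{-1/10}$.

A small pilot sample is set aside. If $n\ge\log^2N_*$, it consists of $\lceil\zeta n\rceil$ records from every center. Otherwise it consists of all records of $\lceil\zeta m\rceil$ centers. Each pilot center divides the budget $\zeta\mu^2$ equally among $5d+2$ rounds.

A \emph{query} is a function $f:\mathcal X\to\R^d$ with $\|f\|\le1$. A center with $n'$ pilot records answers it at cost $\nu^2$ by sending their mean of $f$ plus $N\{0,4I/(n'\nu)^2\}$ noise. Answers from different centers are averaged. A \emph{batch} of at most $K$ queries takes one round. If there are at least $K$ pilot centers, we form $K$ disjoint groups of the largest possible equal size and give one query to each group. Otherwise the local center answers the whole batch, dividing that round's budget by $K$.

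\begin{algorithm}[ht]
\caption{Private Distributed Newton-Like Estimation}\label{alg}
\begin{algorithmic}[1]
\STATE Query the batch $g_1(\theta;\cdot)$ for $\theta$ in a grid of at most $K$ points of $\Theta$ with mesh $O(K^{-1/d})$. Let $\theta^{(0)}$ be a grid point whose answer has the smallest norm.
\STATE For $k\le\log N_*$, query in one batch $g_k$ at $\theta^{(0)}$ and at $\theta^{(0)}+\eta e_l$, $l\le d$, and the columns of $g_kg_k^\T$ at $\theta^{(0)}$. Let $\wh H_k$ be the matrix of difference quotients and $\wh V_k$ the estimated second moment.
\FOR{$t=0,\dots,5d-1$}
\STATE Put the query $g_1(\theta^{(t)};\cdot)$ to all pilot centers. With answer $\bar g$, set $\theta^{(t+1)}=\theta^{(t)}-\wh H_1^{-1}\bar g$.
\ENDFOR
\STATE Put $\wt\theta=\theta^{(5d)}$. For each $k\le\log N_*$ with $\|\wh H_k^{-1}\|\le\log N_*$, let
\begin{align*}
f_k&=-A\wh H_k^{-1}g_k(\wt\theta;\cdot),\\
\wh c_k&=\alpha_N\tr(A\wh H_k^{-1}\wh V_k\wh H_k^{-\T}A^\T)+(1-\alpha_N)\omega(f_k)^2 .
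\end{align*}
Let $f$ be the $f_k$ with the smallest $\wh c_k$, call this value $\wh c$, and let $\Sigma$ attain \eqref{eq:width} for $f$.
\STATE Each center with $n''>0$ remaining records sends their mean of $f$ plus $N[0,\Sigma/\{(1-\zeta)(n''\mu)^2\}]$ noise.
\RETURN $\wh\vartheta=A\wt\theta+{}$the average of these messages, projected onto $A\Theta$.
\end{algorithmic}
\end{algorithm}

In Algorithm \ref{alg}, all iterates and probe points are projected onto $\Theta$. If $\wh H_1$ is singular we skip the updates, and if no $k$ qualifies we take $f=0$ and $\wh c=0$. As in Yin (2022), curvature is recovered from gradient-type messages, and no parallel center transmits a Hessian. Spreading a grid over the centers is an idea of Salehkaleybar et al. (2021).

\begin{theorem}\label{thm:upper}
Algorithm \ref{alg} has Gaussian budget $\mu$. It uses $5d+3$ rounds, in each of which a parallel center sends at most $d$ numbers. Under Assumption \ref{as:g},
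\[
\limsup\ N_*\sup_{P\in\mathcal U_N}\E_P\|\wh\vartheta-\vartheta(P)\|^2\le R_\alpha .
\]
If $q=1$ and $z>0$, then uniformly over $\mathcal U_N$ the interval $\wh\vartheta\pm z\{(\wh c_++\zeta)/N_*\}^{1/2}$ has asymptotic coverage at least $2\Phi(z)-1$, and $\wh c\le R_\alpha+o_P(1)$.
\end{theorem}

The algorithm does not use $P_0$, so a single protocol is optimal at every $P_0$ that satisfies the assumptions.

\begin{corollary}\label{cor}Let Assumptions \ref{as:reg} and \ref{as:g} hold, and suppose that $n\to\infty$ or $\mu\to0$. Then the minimax risk over $\mathcal U_N$, among all $\mu$-private protocols, is $\{R_\alpha+o(1)\}/N_*$. If $R_1>0$, the oracle risk $\{R_1+o(1)\}/N$ is attainable if and only if $n\mu^2\to\infty$.
\end{corollary}

The first statement combines the two theorems. The second follows because \eqref{eq:wfacts} gives $R_\alpha\ge\{\alpha+4(1-\alpha)\}R_1$. The relative efficiency $\alpha R_1/R_\alpha$ does not involve $m$. Adding centers reduces the risk in proportion, but never reduces the relative cost of confidentiality.

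\subsection{Tests and Confidence Intervals}

A bound on quadratic risk does not determine the best coverage or power. Under Gaussian accounting these are determined as well.

\begin{theorem}\label{thm:ci}
Let $q=1$ and $0<R_\alpha<\infty$. Let Assumption \ref{as:reg} hold, and suppose that $\mu\to0$ or $\alpha=1$. Consider any protocols with Gaussian budget $\mu$.
\begin{enumerate}
\item[(1)] Let $P_t$ be a submodel with score $u\in\mathcal T$, and fix $h\in\R$. If a test has limiting size $\gamma\in(0,1)$ at $P_0$, then its power at $t=hN_*^{-1/2}$ is at most
\[
\Phi\{\Phi^{-1}(\gamma)+|h|J_\alpha(u)^{1/2}\}+o(1).
\]
The infimum of $J_\alpha(u)$ over scores with $\E_0(\wt\psi u)=1$ is $1/R_\alpha$.
\item[(2)] For every estimator and every $r>0$,
\[
\limsup\ \inf_{P\in\mathcal U_N}P\{|\wh\vartheta-\vartheta(P)|\le rN_*^{-1/2}\}\le2\Phi(rR_\alpha^{-1/2})-1 .
\]
\end{enumerate}
If Assumption \ref{as:g} also holds, Algorithm \ref{alg} attains the bound in (2). It also yields a test with limiting power $\Phi\{\Phi^{-1}(\gamma)+hR_\alpha^{-1/2}\}$ along every score with $\E_0(\wt\psi u)=1$.
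\end{theorem}

\subsection{Technical Assumptions}\label{sec:as}

The lower bounds need only the regularity that is standard in efficiency theory.

\begin{assump}\label{as:reg}
$\mathcal T$ is a linear space of mean-zero functions in $L^2(P_0)$, and $\wt\psi\in L^2(P_0)^q$ has mean zero. For every $u\in\mathcal T^q$ there is a submodel $P_t\in\mathcal P$ through $P_0$, indexed by $t$ near $0\in\R^q$, with densities $p_t$ such that:
\begin{enumerate}
\item[(a)] $t\mapsto\sqrt{p_t}$ is continuously differentiable in $L^2$, with score $u$ at $t=0$;
\item[(b)] $t\mapsto\vartheta(P_t)$ is continuously differentiable, with Jacobian $\E_0(\wt\psi u^\T)$ at $t=0$.
\end{enumerate}
\end{assump}

\begin{assump}\label{as:g}
There are known functions $g_k:\Theta\times\mathcal X\to\R^d$, $k\ge1$, each bounded together with its first two derivatives in $\theta$, such that $Pg_k\{\theta(P);\cdot\}=0$ for all $P\in\mathcal P$. With $H_k=\E_0\nabla g_k(\theta_0;X)$:
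\begin{enumerate}
\item[(a)] $\theta_0$ is the only zero of $\E_0g_1(\theta;X)$, and $H_1$ is nonsingular;
\item[(b)] the infimum of $c_\alpha\{-AH_k^{-1}g_k(\theta_0;\cdot)\}$ over all $k$ with $H_k$ nonsingular equals $R_\alpha$.
\end{enumerate}
\end{assump}

\begin{prop}\label{pr:models}
Both assumptions hold, for every $\alpha\in[0,1]$, in the following settings.
\begin{enumerate}
\item[(1)] \emph{$M$-estimation.} The loss $L(\theta;x)$ is convex, its derivatives in $\theta$ of orders one to three are bounded, and its gradient is continuous in $x$ on a Polish space $\mathcal X$. The model contains all laws whose risk has a unique minimizer $\theta(P)$, interior to $\Theta$. The law $P_0$ has full support, and $I_0=\E_0\nabla^2L(\theta_0;X)$ is nonsingular.
\item[(2)] \emph{Regression with an unknown design.} The record $X=(Y,S)$ is Euclidean, $Y$ has conditional density $p_\theta(y\mid s)$, and the law of $S$ is arbitrary subject to identifiability. As an element of $L^1$, $p_\theta(\cdot\mid s)$ is continuous in $s$ and twice continuously differentiable in $\theta$, with derivatives bounded for bounded $s$. Under the design of $P_0$, the map $\theta\mapsto\sqrt{p_\theta}$ is continuously differentiable in $L^2$ near $\theta_0$, with nonsingular information. A function $g_1$ as in Assumption \ref{as:g}(a) exists.
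\end{enumerate}
\end{prop}

Setting (2) includes parametric models, by omitting $S$. It also includes logistic, Poisson and normal linear regression with, for example, nondegenerate Gaussian covariates under $P_0$. In these three models $P_\theta(Y>0\mid S)=F(S^\T\theta)$, where $F'>0$ and $F',F''$ are bounded. We may take
\[
g_1(\theta;X)=(1+\|S\|)^{-3}S\{F(S^\T\theta)-1(Y>0)\},
\]
whose expectation is strictly monotone in $\theta$ and has a positive definite Jacobian.

\section{Examples}

In this section $\lambda=\alpha/(1-\alpha)\in(0,\infty)$ denotes the limit of $n\mu^2$. Then $N$ times the optimal risk converges to
\[
R_\alpha/\alpha=\inf_{\psi\in\mathcal I}\{\E_0\|\psi\|^2+\omega(\psi)^2/\lambda\}.
\]
We take $A=I$.

\subsection{$M$-Estimation without a Model}

In setting (1) the influence function is unique. With $Q_{11}=\E_0\{\nabla L(\theta_0;X)\nabla L(\theta_0;X)^\T\}$,
\[
R_\alpha/\alpha=\tr(I_0^{-1}Q_{11}I_0^{-1})+\lambda^{-1}\,\omega\{I_0^{-1}\nabla L(\theta_0;\cdot)\}^2 .
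\]
Hence gradients with suitably shaped Gaussian noise are optimal among all private messages.

\subsection{Likelihood Models}

When the model is specified, it pays to clip the score. For a one-parameter model with score $u$, Lemma \ref{lm:clip} gives $R_\alpha/\alpha=1/\E_0(\psi u)$, where
\[
\psi=\min\{\max(u,a),b\},\qquad \E_0(u-b)_+=\E_0(a-u)_+=(b-a)/\lambda .
\]

For a normal mean, $b=-a=k$ solves $\phi(k)-k\Phi(-k)=2k/\lambda$, and the optimal relative efficiency is $2\Phi(k)-1$. This is the equation of Huber (1964) for contamination level $4/(4+\lambda)$. Thus Huber's estimator with Gaussian noise is asymptotically optimal among all private procedures. Table \ref{tab} evaluates the formula. For instance, centers with $n=144$ and $\mu=1/2$ have $\lambda=36$, for which the asymptotic efficiency is $75\%$.

\begin{table}[ht]
\centering
\caption{Optimal relative efficiency for a normal mean, for any $m$.}\label{tab}
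\begin{tabular}{cccccc}\hline
$\lambda=n\mu^2$ & 4 & 16 & 36 & 76 & 396\\ \hline
$k$ & 0.44 & 0.86 & 1.14 & 1.40 & 1.95\\
efficiency & 0.34 & 0.61 & 0.75 & 0.84 & 0.95\\ \hline
\end{tabular}
\end{table}

Suppose next that the score $u\in\R^d$ is spherically symmetric. Let $k$ solve $\E_0(\|u\|-k)_+=4kd/\lambda$, and put
\[
\psi=u\min(1,k/\|u\|),\qquad J=\E_0(\psi^\T u)=\E_0\|\psi\|^2+4k^2d/\lambda .
\]
Then $R_\alpha/\alpha=d^2/J$. Indeed, $d\psi/J$ is an influence function and $\omega(\psi)^2\le4k^2d$, which gives one inequality. For the other, take $f\in\mathcal I$, with $\Sigma$ attaining its width, and put $e=u/\|u\|$. Conditioning on $u$ and pairing $u$ with $-u$ gives
\[
\E_0\{f^\T(u-\psi)\}\le\tfrac12\E_0\{(\|u\|-k)_+(e^\T\Sigma e)^{1/2}\}\le2k\sqrt d\,\omega(f)/\lambda .
\]
By the Cauchy--Schwarz inequality, $d^2=\{\E_0(f^\T u)\}^2\le J\{\E_0\|f\|^2+\omega(f)^2/\lambda\}$. The formula also applies to logistic regression at $\theta_0=0$ with spherical covariates, because there $\E_0(\psi\mid S)=0$.

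\subsection{Scope}

Three cases are not settled exactly. If $n$ is bounded and $\mu\le1$ is fixed, our bounds differ by the factor $1+C_0\mu$, and we have not optimized $C_0$. Under pure differential privacy Theorem \ref{thm:lower} applies, but our Gaussian protocol is not permitted. For growing $d$, Proposition \ref{pr:info} remains valid, but we prove attainability only for fixed $d$. We also do not bound the cost of computing \eqref{eq:width}.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Amorino, C. and Gloter, A. (2025). Factorization by extremal privacy mechanisms: new insights into efficiency. Preprint.
\item Avella-Medina, M. (2021). Privacy-preserving parametric inference: a case for robust statistics. \emph{J. Amer. Statist. Assoc.} 116.
\item Avella-Medina, M., Bradshaw, C. and Loh, P.-L. (2023). Differentially private inference via noisy optimization. \emph{Ann. Statist.} 51.
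\item Barnes, L. P., Han, Y. and \"Ozg\"ur, A. (2020). Lower bounds for learning distributions under communication constraints via Fisher information. \emph{J. Mach. Learn. Res.} 21.
\item Bun, M. and Steinke, T. (2016). Concentrated differential privacy: simplifications, extensions, and lower bounds. \emph{TCC}.
\item Cai, T. T., Chakraborty, A. and Vuursteen, L. (2024). Optimal federated learning for nonparametric regression with heterogeneous distributed differential privacy constraints. Preprint.
\item Cai, T. T., Wang, Y. and Zhang, L. (2021). The cost of privacy: optimal rates of convergence for parameter estimation with differential privacy. \emph{Ann. Statist.} 49.
\item Cai, T. T., Wang, Y. and Zhang, L. (2023). Score attack: a lower bound technique for optimal differentially private learning. Preprint.
\item Canonne, C. L., Kamath, G., McMillan, A., Smith, A. and Ullman, J. (2019). The structure of optimal private tests for simple hypotheses. \emph{STOC}.
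\item Dong, J., Roth, A. and Su, W. J. (2022). Gaussian differential privacy. \emph{J. R. Stat. Soc. B} 84.
\item Duchi, J. C. and Ruan, F. (2024). The right complexity measure in locally private estimation: it is not the Fisher information. \emph{Ann. Statist.} 52.
\item Dwork, C. and Lei, J. (2009). Differential privacy and robust statistics. \emph{STOC}.
\item Fan, J., Guo, Y. and Wang, K. (2023). Communication-efficient accurate statistical estimation. \emph{J. Amer. Statist. Assoc.} 118.
\item Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.
\item Hampel, F. R. (1974). The influence curve and its role in robust estimation. \emph{J. Amer. Statist. Assoc.} 69.
\item Huber, P. J. (1964). Robust estimation of a location parameter. \emph{Ann. Math. Statist.} 35.
\item Jordan, M. I., Lee, J. D. and Yang, Y. (2019). Communication-efficient distributed statistical inference. \emph{J. Amer. Statist. Assoc.} 114.
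\item Ke, J., Wang, J. and Zhang, J.-F. (2025). Privacy-preserving Cram\'er--Rao lower bound. Preprint.
\item Lowy, A. and Razaviyayn, M. (2023). Private federated learning without a trusted server: optimal algorithms for convex losses. \emph{ICLR}.
\item McMillan, A., Smith, A. and Ullman, J. (2022). Instance-optimal differentially private estimation. Preprint.
\item Nikolov, A. and Tang, H. (2024). General Gaussian noise mechanisms and their optimality for unbiased mean estimation. \emph{ITCS}.
\item Salehkaleybar, S., Sharifnassab, A. and Golestani, S. J. (2021). One-shot federated learning: theoretical limits and algorithms to achieve them. \emph{J. Mach. Learn. Res.} 22.
\item Smith, A. (2011). Privacy-preserving statistical estimation with optimal convergence rates. \emph{STOC}.
\item Smith, A. and Thakurta, A. (2022). Fully adaptive composition for Gaussian differential privacy. Preprint.
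\item Steinberger, L. (2024). Efficiency in local differential privacy. \emph{Ann. Statist.} 52.
\item Wang, C., Zhu, L. and Zhu, X. (2024). Distributed quasi-Newton robust estimation under differential privacy. arXiv:2408.12353.
\item Wang, J., Kolar, M., Srebro, N. and Zhang, T. (2017). Efficient distributed learning with sparsity. \emph{ICML}.
\item Yin, Z. (2022). Communication-efficient distributed Newton-like optimization with gradients and $M$-estimators. arXiv:2207.06253.
\item Zhang, Y., Duchi, J. C. and Wainwright, M. J. (2013). Communication-efficient algorithms for statistical optimization. \emph{J. Mach. Learn. Res.} 14.
\end{list}}

\section*{Appendix}

\section*{Proof of Proposition \ref{pr:info}}

Let $W_i=\sum_{j\in\mathcal M_i}u(X_j)$ and $U_i=\E(W_i\mid\tau)$. The pairs (records, seed) of different centers are independent. They remain conditionally independent after each message, because given the past a message is a function of one pair. Hence $\E(U_i^\T U_{i'})=\E(W_i^\T W_{i'})=0$ for $i\ne i'$, and the left side of the proposition is $\sum_i\E\|U_i\|^2$.

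Fix $i$, and put $\kappa=1+C_0\mu$ with $C_0$ from Lemma \ref{lm:three}. Let $D^{j\to x}$ be $D$ with its $j$th record replaced by $x$. Define
\[
F(D)=Q_DU_i,\qquad \Gamma=\E\Var(U_i\mid D),\qquad \psi_j(x)=\E F(D^{j\to x}),\quad j\in\mathcal M_i .
\]
The datasets $D$, $D^{j\to x}$ and $D^{j\to x'}$ are pairwise neighbors. For almost every $D$ we have $U_i\in L^2(Q_D)$. For such $D$, Lemma \ref{lm:three} gives, for all $x,x'$ and all $a\in\R^q$,
\[
[a^\T\{F(D^{j\to x})-F(D^{j\to x'})\}]^2\le\kappa\mu^2\,a^\T\Var(U_i\mid D)\,a .
\]
Taking $x'=X_j$ shows that $\psi_j(x)$ is well defined for every $x$. Averaging over $D$ and applying Jensen's inequality shows that $\Sigma=\kappa\mu^2\Gamma$ is feasible in \eqref{eq:width}. Thus
\[
\omega(\psi_j)^2\le\kappa\mu^2\tr\Gamma .
\]

The variables $\psi_j(X_j)=\E\{F(D)\mid X_j\}$ have mean zero, and are projections of $F(D)$ onto orthogonal subspaces. Therefore
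\begin{align*}
\E\|U_i\|^2&=\E\|F(D)\|^2+\tr\Gamma\\
&\ge\sum_{j\in\mathcal M_i}\Big\{P\|\psi_j\|^2+\frac{\omega(\psi_j)^2}{\kappa n\mu^2}\Big\}
\ge\sum_{j\in\mathcal M_i}\frac{c_{\alpha_N}(\psi_j)}{\kappa\alpha_N}.
\end{align*}
On the other hand, $\E\|U_i\|^2=\E(U_i^\T W_i)=\sum_{j\in\mathcal M_i}P(\psi_j^\T u)$. Subtracting the inequality from twice this identity gives
\[
\E\|U_i\|^2\le\sum_{j\in\mathcal M_i}\Big\{2P(\psi_j^\T u)-\frac{c_{\alpha_N}(\psi_j)}{\kappa\alpha_N}\Big\}\le n\kappa\alpha_NJ_{\alpha_N}(u;P).
\]
The last step uses $\psi_j/(\kappa\alpha_N)$ in \eqref{eq:J}. Summing over $i$ completes the proof.

\section*{Proof of Theorem \ref{thm:lower}}

We use the van Trees argument (Gill and Levit, 1995). Projecting onto $A\Theta$ does not increase the error, so we may assume that $\wh\vartheta$ is bounded. Fix $u\in\mathcal T^q$, with submodel $P_t$ and scores $u_t$. By Assumption \ref{as:reg}, $\sqrt{p_t}\to\sqrt{p_0}$ and $u_t\sqrt{p_t}\to u\sqrt{p_0}$ in $L^2$ as $t\to0$.

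Let $\pi$ be a smooth, compactly supported density on $\R^q$ with $j_\pi=\int\|\nabla\pi\|^2/\pi<\infty$. For fixed $s>0$, let $\pi_N$ be $\pi$ rescaled by the factor $sN_*^{-1/2}$, and draw $t$ from $\pi_N$. For large $N_*$, all the resulting laws lie in $\mathcal U_N$. Put
\[
U_t=\E_t\Big\{\sum_ju_t(X_j)\,\Big|\,\tau\Big\},\qquad V=U_t+\nabla\log\pi_N(t).
\]
The map $t\mapsto\E_t\wh\vartheta$ is continuously differentiable with Jacobian $\E_t(\wh\vartheta U_t^\T)$, and $\E_tU_t=0$. Integration by parts gives
\[
\E[\{\wh\vartheta-\vartheta(P_t)\}^\T V]=\E\{\operatorname{div}_t\vartheta(P_t)\}\to\E_0(\wt\psi^\T u).
\]
Also, $\E\|V\|^2=\E\|U_t\|^2+j_\pi N_*/s^2$.

If $\mu\le1$, put $N'=(1+C_0\mu)N_*$. Proposition \ref{pr:info} and Lemma \ref{lm:dual}(2) give
\[
\limsup\E\|U_t\|^2/N'\le J_\alpha(u).
\]
If $\alpha=1$, the same holds for any $\mu$ with $N'=N_*$, since $\E_t\|U_t\|^2\le NP_t\|u_t\|^2$ and $J_1(u)=\E_0\|u\|^2$. In both cases,
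\[
N'\E\|\wh\vartheta-\vartheta(P_t)\|^2\ge2\E[\{\wh\vartheta-\vartheta(P_t)\}^\T V]-\E\|V\|^2/N' .
\]
The lower limit of the right side is at least $2\E_0(\wt\psi^\T u)-J_\alpha(u)-j_\pi/s^2$. Let $s\to\infty$, take the supremum over $u$, and apply Lemma \ref{lm:dual}(1).

\section*{Proof of Theorem \ref{thm:upper}}

A Gaussian release is $\nu$-Gaussian private if its mean changes by at most $\nu$ in Mahalanobis norm between neighbors. For every dataset, each center therefore spends at most $\zeta\mu^2$ on the pilot and $(1-\zeta)\mu^2$ on the last round. The counts of rounds and message lengths are immediate.

It suffices to prove the other claims along an arbitrary sequence $P=P_N\in\mathcal U_N$. Write $\theta=\theta(P)$, $M=N_*$ and $b=1/(10d)$.

\subsection*{Accuracy of the answers}

We have $1/M=1/(mn)+1/(mn^2\mu^2)$. An answer averaged over all pilot centers therefore has a sub-Gaussian error with variance proxy $O(\zeta^{-3}/M)$. In a batch the proxy is $O(K\zeta^{-3}/M)$ if groups are used. It is $O(K^2\zeta^{-3}/M)$ if the local center answers alone, because there are then fewer than $K$ pilot centers.

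Every query is $g_k(\theta';\cdot)$ or a column of $g_kg_k^\T(\theta';\cdot)$, with $k\le\log M$ and $\theta'\in\Theta$. These functions are uniformly Lipschitz in $\theta'$. Hoeffding's inequality on a $1/M$-net of $\Theta$ controls all their sampling errors simultaneously, so the adaptive choice of queries is harmless. Together with Gaussian tail bounds, this gives an event $\mathcal E$, determined by the pilot and of probability $1-O(M^{-2})$, on which
\begin{itemize}
\item every batch answer has error at most $M^{-1/5}$;
\item every answer in the loop has error at most $M^{-1/2+o(1)}$.
\end{itemize}

\subsection*{The pilot estimator}

Since $P\to P_0$ in total variation, $Pg_1(\theta';\cdot)$ and its Jacobian converge uniformly in $\theta'$. Assumption \ref{as:g}(a) and compactness imply that $\theta\to\theta_0$. They also give $c>0$ such that, for large $M$, $\|Pg_1(\theta';\cdot)\|\ge c\|\theta'-\theta\|$ on $\Theta$. Hence, on $\mathcal E$,
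\[
\|\theta^{(0)}-\theta\|=O(K^{-1/d}+M^{-1/5})=O(M^{-b}).
\]
Let $H_{k,P}=P\nabla g_k(\theta;\cdot)$ and $V_{k,P}=P(g_kg_k^\T)(\theta;\cdot)$. Uniformly in $k\le\log M$,
\begin{align*}
\|\wh H_k-H_{k,P}\|&=O(\eta+M^{-1/5}/\eta+M^{-b})=O(M^{-b}),\\
\|\wh V_k-V_{k,P}\|&=O(M^{-b}).
\end{align*}
By Taylor's theorem, the errors $\delta_t=\|\theta^{(t)}-\theta\|$ satisfy
\[
\delta_{t+1}\le C(M^{-b}+\delta_t)\delta_t+M^{-1/2+o(1)} .
\]
Since $(5d+1)b>1/2$, we obtain $\|\wt\theta-\theta\|\le M^{-1/2+o(1)}$.

Each fixed $k$ with $H_k$ nonsingular eventually qualifies in the selection step. For such $k$, $f_k$ converges uniformly to $-AH_k^{-1}g_k(\theta_0;\cdot)$. By \eqref{eq:wfacts}, $\wh c_k$ converges to the cost $c_\alpha$ of this function. Assumption \ref{as:g}(b) gives $\wh c\le R_\alpha+o(1)$ on $\mathcal E$.

\subsection*{The last round}

Condition on a pilot outcome in $\mathcal E$. The remaining records are independent of it. For the selected $k$,
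\[
A(\wt\theta-\theta)+Pf=A\wh H_k^{-1}\{(\wh H_k-H_{k,P})(\wt\theta-\theta)+O(\|\wt\theta-\theta\|^2)\}.
\]
So the bias before projection is at most $M^{-1/2-b+o(1)}$. The last round uses a fraction $1-O(\zeta)$ of the centers, of their records and of their budget. Thus $M$ times the trace of the conditional variance is
\[
\{1+O(\zeta)\}\{\alpha_N\tr\Var_Pf+(1-\alpha_N)\tr\Sigma\}=\{1+O(\zeta)\}\,\wh c+O(M^{-b+o(1)}).
\]
The error is bounded off $\mathcal E$, so that event contributes $O(M^{-2})$ to the risk. This proves the risk bound.

For $q=1$, $M^{1/2}$ times the centered error before projection is a Gaussian variable plus a sum of independent terms bounded by $CM^{-1/2}\log M$. Divide by $(\wh c_++\zeta)^{1/2}$. The bias remains negligible, and by Lindeberg's theorem every subsequential limit is centered normal with variance at most one. This proves the coverage statement.

\section*{Proof of Theorem \ref{thm:ci}}

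Fix a nonzero $u\in\mathcal T$ with submodel $P_t$, and put $\sigma^2=J_\alpha(u)$. For a transcript event $B$, let $\beta(h)=P_t(B)$ with $t=hN_*^{-1/2}$. Randomized tests are included by appending public randomness. We claim that, uniformly in $B$ and in bounded $h$,
\begin{equation}\label{eq:ode}
|\beta'(h)|\le\sigma\,\phi[\Phi^{-1}\{\beta(h)\}]+o(1).
\end{equation}
For $u=0$ the Cauchy--Schwarz inequality and the bound on $U_t$ in the proof of Theorem \ref{thm:lower} give \eqref{eq:ode} directly.

\subsection*{Proof of the claim}

We have $\beta'(h)=N_*^{-1/2}\E_t\{1_B\sum_ju_t(X_j)\}$. Suppose first that $\alpha<1$. If $\alpha>0$, let $\psi$ be the clipped score of Lemma \ref{lm:clip}. If $\alpha=0$, let $\psi=0$. Put $c=\E_0(u-\psi)_+$. By that lemma,
\begin{equation}\label{eq:sig}
\sigma^2=\E_0\psi^2/\alpha+c^2/(1-\alpha),
\end{equation}
where the first term is absent if $\alpha=0$.

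The remainder $v_t=u_t-(\psi-P_t\psi)$ has mean zero under $P_t$, and $c_t=P_t(v_t)_+\to c>0$. Independently of $(D,\tau)$, draw $X^+$ and $X^-$ from the laws $(\pm v_t)_+\,dP_t/c_t$. Then
\[
\E_t\{1_Bv_t(X_j)\}=c_t\,\E_t\{Q_{D^{j\to X^+}}(B)-Q_{D^{j\to X^-}}(B)\}.
\]
Draw also a uniform position in $\{1,\dots,n\}$. Let $D^{i,\pm}$ be $D$ with the record in that position of center $i$ replaced by $X^\pm$, and define $\Delta$ as in Lemma \ref{lm:cx}. Summing the last display over all records gives
\[
\beta'(h)=\E_t\{1_B(T+\kappa_t\Delta)\},
\]
where
\[
T=N_*^{-1/2}\sum_j\{\psi(X_j)-P_t\psi\},\qquad \kappa_t=\frac{c_tn\sqrt m\,\mu}{N_*^{1/2}}=\frac{c_t}{(1-\alpha_N)^{1/2}} .
\]
Given $D$ and the auxiliary draws, $T$ is fixed and Lemma \ref{lm:cx} applies. For every $x\in\R$, with $Z$ independent of $T$,
\begin{align*}
\beta'(h)&\le x\beta(h)+\E_t(T+\kappa_t\Delta-x)_+\\
&\le x\beta(h)+\E_t(T+\kappa_tZ-x)_++C\kappa_t\sqrt\mu .
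\end{align*}
By the central limit theorem and \eqref{eq:sig}, $T+\kappa_tZ$ converges in law to $\sigma Z$, with bounded second moments. Hence, uniformly in $x$,
\[
\beta'(h)\le x\beta(h)+\E(\sigma Z-x)_++o(1).
\]
If $\alpha=1$, the same inequality follows from Lindeberg's theorem for $N_*^{-1/2}\sum_ju_t(X_j)$, without using privacy. Finally,
\[
\inf_x\{xp+\E(\sigma Z-x)_+\}=\sigma\phi\{\Phi^{-1}(p)\}.
\]
Applying the resulting bound to $B$ and to its complement proves \eqref{eq:ode}.

\subsection*{The two statements}

By \eqref{eq:ode} the functions $\beta$ are equicontinuous on bounded intervals. Any uniform limit satisfies $|\beta'|\le\sigma\phi\{\Phi^{-1}(\beta)\}$ almost everywhere. So either the limit is identically $0$ or $1$, or $\Phi^{-1}(\beta)$ is $\sigma$-Lipschitz. This proves the power bound. Since $J_\alpha$ is homogeneous of degree two, Lemma \ref{lm:dual}(1) gives $R_\alpha=\sup_{u\ne0}\{\E_0(\wt\psi u)\}^2/J_\alpha(u)$. This completes (1).

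The Lipschitz property also gives, for fixed $h,h'$ and uniformly in $B$,
\begin{equation}\label{eq:tv}
|\beta(h)-\beta(h')|\le2\Phi(\sigma|h-h'|/2)-1+o(1).
\end{equation}
For (2), take $u$ with $\E_0(\wt\psi u)=1$, and fix $r'>r$ and an integer $k$. Let $P^{(l)}$ correspond to $h_l=2lr'$, $l=1,\dots,k$, and put $Y=N_*^{1/2}\{\wh\vartheta-\vartheta(P_0)\}$. For large $N_*$, coverage under $P^{(l)}$ implies $h_l-r'<Y\le h_l+r'$. The $k$ coverage probabilities therefore sum to at most
\[
1+\sum_{l<k}\{P^{(l)}(Y\le h_l+r')-P^{(l+1)}(Y\le h_l+r')\}.
\]
By \eqref{eq:tv}, the smallest of them is at most $1/k+2\Phi(\sigma r')-1+o(1)$. Let $k\to\infty$ and $r'\downarrow r$, and minimize over $u$.

For attainment, recall from the proof of Theorem \ref{thm:upper} that the normalized error is conditionally asymptotically normal, with variance $\wh c+o(1)\le R_\alpha+o(1)$. This gives equality in (2). Adding public $N\{0,(R_\alpha-\wh c)_+/N_*\}$ noise makes the limiting variance exactly $R_\alpha$, and the one-sided test then has the stated power.

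\section*{Proof of Proposition \ref{pr:models}}

\subsection*{The first statement}

Let $\mathcal T$ consist of all bounded mean-zero functions, and use $dP_t=(1+t^\T u)\,dP_0$. Convexity and the implicit function theorem give Assumption \ref{as:reg}, with $\wt\psi=-AI_0^{-1}\nabla L(\theta_0;\cdot)$. Since $\mathcal T$ is dense among mean-zero functions, every influence function equals $\wt\psi$ almost surely. By continuity and full support, no version has smaller width. Assumption \ref{as:g} therefore holds with $g_k=\nabla L$ for all $k$.

\subsection*{The second statement}

Let $\dot\ell$ be the score for $\theta$. Take $\mathcal T=\{a^\T\dot\ell+b(S)\}$, with $a\in\R^d$ and $b$ bounded and centered. Shifting $\theta$ and tilting the design linearly gives Assumption \ref{as:reg}, with
\[
\mathcal I=\{\psi:\ \E_0(\psi\mid S)=0,\ \E_0(\psi\dot\ell^\T)=A\}.
\]
Consider $\R^d$-valued step functions $f(y,s)$ that vanish for $s$ outside a dyadic box and take rational values on a finite dyadic product partition, with unbounded cells allowed in $y$. Let $g_2,g_3,\dots$ enumerate the functions $\E_\theta(f\mid S)-f$. They are unbiased, bounded and have bounded derivatives, and the list does not depend on $P_0$. Differentiating $Pg_k\{\theta(P);\cdot\}=0$ along submodels shows that $-H_k^{-1}g_k(\theta_0;\cdot)$ is an influence function for $\theta$ whenever $H_k$ is nonsingular. So the infimum in Assumption \ref{as:g}(b) is at least $R_\alpha$.

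Conversely, take $\psi\in\mathcal I$ of finite cost. Let $\psi^1=-H_1^{-1}g_1(\theta_0;\cdot)$, and let $A^+$ be a right inverse of $A$. Then $\psi^\circ=\psi^1+A^+(\psi-A\psi^1)$ is an influence function for $\theta$ with $A\psi^\circ=\psi$. It is bounded if $\alpha<1$.

Let $f$ be the $P_0$-conditional mean of $\psi^\circ$ on each cell of a partition as above, and let $f=0$ on null cells and outside the box. Refine the partition first, and then enlarge the box. By martingale convergence, $f\to\psi^\circ$ in $L^2$. Hence $e=\E_{\theta_0}(f\mid S)\to0$ in $L^2$, and the Jacobian $H=\E_0(f\dot\ell^\T)$ tends to $I$. The associated influence function $AH^{-1}(f-e)$ thus converges to $\psi$ in $L^2$. This suffices when $\alpha=1$.

For $\alpha<1$ we also need its width. The values of $Af$ lie in the closed convex hull of the range of $\psi$, which contains $0$. So $\omega(Af)\le\omega(\psi)$. On a covariate cell of positive probability, $e$ has mean zero. Its oscillation there is at most
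\[
\sup\|\psi^\circ\|\ \sup_{s,s'\text{ in the cell}}\|p_{\theta_0}(\cdot\mid s)-p_{\theta_0}(\cdot\mid s')\|_{L^1},
\]
which tends to zero uniformly on a fixed box. Elsewhere $e=0$. Thus $\sup\|e\|\to0$, and \eqref{eq:wfacts} gives $\omega\{AH^{-1}(f-e)\}\le\omega(\psi)+o(1)$. Rounding the values of $f$ to rationals changes the cost arbitrarily little.

\section*{Technical Lemmas}

\begin{lemma}\label{lm:three}
There is an absolute constant $C_0$ with the following property. If every ordered pair among $Q_0,Q_1,Q_2$ satisfies \eqref{eq:zcdp} with $\mu\le1$, then for $f\in L^2(Q_0)$,
\[
(Q_1f-Q_2f)^2\le\mu^2(1+C_0\mu)\Var_{Q_0}f .
\]
\end{lemma}
\begin{proof}
The three laws are mutually absolutely continuous. Let $q_0,q_1,q_2$ be their densities, and put $\ell=\log(q_1/q_2)$ and $\ell'=\log(q_2/q_0)$. Applying \eqref{eq:zcdp} in both directions gives $Q_2e^{\pm a\ell}\le e^{a(a+1)\mu^2/2}$ for $a>1$, and likewise for $\ell'$. Take $a=8/\mu$. Since $|e^\ell-1|\le\mu e^{2|\ell|/\mu}$, both $Q_2(e^\ell-1)^4$ and $Q_2(e^{\ell'}-1)^4$ are at most $C\mu^4$. Hence
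\begin{align*}
\int\frac{(q_1-q_2)^2}{q_0}&=Q_2(e^\ell-1)^2+Q_2\{(e^\ell-1)^2(e^{\ell'}-1)\}\\
&\le e^{\mu^2}-1+C\mu^3\le\mu^2(1+C_0\mu).
\end{align*}
Apply the Cauchy--Schwarz inequality to $\int(f-Q_0f)(q_1-q_2)$.
\end{proof}

\begin{lemma}\label{lm:dual}
Let Assumption \ref{as:reg} hold.
\begin{enumerate}
\item[(1)] $R_\alpha=\sup_{u\in\mathcal T^q}\{2\E_0(\wt\psi^\T u)-J_\alpha(u)\}$, where both sides may be infinite.
\item[(2)] Along a submodel, if $t\to0$ and $\alpha_N\to\alpha$, then $\limsup J_{\alpha_N}(u_t;P_t)\le J_\alpha(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Regard $c_\alpha$ as a function on the mean-zero subspace of $L^2(P_0)^q$, by minimizing over versions. It is convex. It is also lower semicontinuous. Indeed, if $\psi_k\to\psi$ in $L^2$ with bounded feasible matrices $\Sigma_k$, then along a subsequence $\psi_k$ converges almost surely and $\Sigma_k\to\Sigma$. The matrix $\Sigma$ is feasible for a version of $\psi$.

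Thus $c_\alpha$ and $J_\alpha$ are convex conjugates for the pairing $2\E_0(\psi^\T u)$. By \eqref{eq:wfacts}, $c_\alpha(\psi)\ge\E_0\|\psi\|^2$. So $0\le J_\alpha(u)\le\E_0\|u\|^2$, and $J_\alpha$ is continuous. Fenchel--Rockafellar duality shows that the supremum equals the infimum of $c_\alpha(\wt\psi+\xi)$ over mean-zero $\xi$ orthogonal to $\mathcal T^q$. This is $R_\alpha$.

(2) If $\alpha=1$, use $J_{\alpha_N}(u_t;P_t)\le P_t\|u_t\|^2\to\E_0\|u\|^2=J_1(u)$. If $\alpha<1$, it suffices in \eqref{eq:J} to consider centered $\psi$ with a nonnegative objective. For these, \eqref{eq:wfacts} gives
\[
\sup\|\psi\|\le\omega(\psi)\le2P_t\|u_t\|/(1-\alpha_N)\le C .
\]
Since $p_t\to p_0$ and $u_tp_t\to up_0$ in $L^1$, the objective converges uniformly over such $\psi$.
\end{proof}

\begin{lemma}\label{lm:clip}
Let $u\in L^2(P_0)$ be scalar, centered and nonzero. Then $J_0(u)=(\E_0u_+)^2$. For $0<\alpha<1$ and $\lambda=\alpha/(1-\alpha)$, there are $a<0<b$ with
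\[
\E_0(u-b)_+=\E_0(a-u)_+=c,\qquad c=(b-a)/\lambda .
\]
The function $\psi=\min\{\max(u,a),b\}$ is centered, and
\[
\alpha J_\alpha(u)=\E_0(\psi u)=\E_0\psi^2+\lambda c^2 .
\]
\end{lemma}
\begin{proof}
For any centered $v$ and bounded $f$, $\E_0(fv)\le\omega(f)\E_0v_+$, with equality at $f=1(v>0)$. This gives $J_0$.

For $0<c\le\E_0u_+$, the two tail equations determine $a$ and $b$ continuously. Their difference $b-a$ decreases to zero as $c$ increases to $\E_0u_+$, so $b-a=\lambda c$ has a solution. The tail equations give $\E_0\psi=0$ and $\E_0(\psi u)=\E_0\psi^2+(b-a)c$. For centered bounded $f$,
\[
\E_0(fu)\le\E_0(f\psi)+c\,\omega(f)\le\{\E_0f^2+\omega(f)^2/\lambda\}^{1/2}(\E_0\psi^2+\lambda c^2)^{1/2},
\]
with equality at $f=\psi$. Optimizing over multiples of $f$ in \eqref{eq:J} finishes the proof.
\end{proof}

\begin{lemma}\label{lm:cx}
Let a protocol have Gaussian budget $\mu\le1$. Fix $D$. For each $i$, let $D^{i,+}$ and $D^{i,-}$ be obtained from $D$ by replacing the same record of $\mathcal M_i$ by two arbitrary values. Put
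\[
\Delta=\frac1{\sqrt m\,\mu}\sum_{i=1}^m\frac{dQ_{D^{i,+}}-dQ_{D^{i,-}}}{dQ_D}.
\]
Then $Q_D(\Delta-x)_+\le\E(Z-x)_++C\sqrt\mu$ for all $x\in\R$, with $C$ absolute.
\end{lemma}
\begin{proof}
We work under $Q_D$. Suppose that message $t$ is sent by center $i=i(t)$ with parameter $\nu_t$. Let $k_t^0$ and $k_t^\pm$ be its kernels at $D$ and $D^{i,\pm}$, and put $\rho_t^\pm=dk_t^\pm/dk_t^0$ and $\xi_t=\rho_t^+-\rho_t^-$. Given the past, $\rho_t^\pm$ has mean one and second moment at most $e^{\nu_t^2}$.

\emph{Linearization.} Let $\Lambda^\pm_{i,t}$ be the product of the $\rho^\pm_s$ over the messages of center $i$ up to time $t$. This is a martingale with final value $dQ_{D^{i,\pm}}/dQ_D$. Its second moment is at most $e^{\mu^2}$, so Doob's inequality gives $\E\max_t(\Lambda_{i,t}^\pm-1)^2\le8\mu^2$. Telescoping yields
\[
\sqrt m\,\mu\Delta=\sum_t\xi_t+\sum_t\{(\Lambda^+_{i(t),t-1}-1)(\rho_t^+-1)-(\Lambda^-_{i(t),t-1}-1)(\rho_t^--1)\}.
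\]
The last sum is a martingale. Since each center's $\nu_t^2$ sum to at most $\mu^2$, its second moment is at most $Cm\mu^4$. It therefore contributes at most $C\mu$ to $\E(\Delta-x)_+$.

\emph{One message.} Condition on the past and drop the index $t$. Let $0\le f\le1$ have $k^0f=\Phi(y)$ with $y$ finite. The numbers $\Phi^{-1}(k^\pm f)$ are within $\nu$ of $y$ and of each other. Hence
\[
k^0(f\xi)=k^+f-k^-f\le\nu\phi(y)e^{\nu|y|}\le\nu\phi(y)+\nu^2e^{2|y|}\phi(y).
\]
Put $\chi(z)=ze^{2|z|}$ and $Y=\nu Z+\nu^2\chi(Z)$. Since $\chi$ is odd, the right side is at most $\E\{Y1(Z>-y)\}$, and the event $\{Z>-y\}$ has probability $k^0f$. Taking $f=1(\xi>a)$ shows that $k^0(\xi-a)_+\le\E(Y-a)_+$ for every $a$; the cases $k^0f\in\{0,1\}$ are immediate. Both $\xi$ and $Y$ have mean zero, so $\xi$ is dominated by $Y$ in convex order.

\emph{Summation.} Let $F$ be convex with $0\le F''\le B$. Put
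\[
V(y,w)=\E F(y+\sqrt w\,Z),\qquad w_t=m\mu^2-\sum_{s\le t}\nu_s^2 .
\]
The variable $w_t$ is nonnegative and is known before message $t$. Convex order, Taylor's theorem and $\E\chi(Z)=0$ give, conditionally on the past,
\[
\E V(y+\xi_t,w_t)\le\E V\{y+\nu_tZ+\nu_t^2\chi(Z),w_t\}\le V(y,w_{t-1})+CB\nu_t^3 .
\]
Apply this with $y=\sum_{s<t}\xi_s$ and sum over $t$. Since $F\le V(\cdot,w)$ and $\sum_t\nu_t^3\le m\mu^3$,
\[
\E F\Big(\sum_t\xi_t\Big)\le\E F(\sqrt m\,\mu Z)+CBm\mu^3 .
\]
Finally take $F(y)=\E\{y/(\sqrt m\,\mu)-x+\sqrt\mu\,Z\}_+$. This function is within $\sqrt\mu$ of $\{y/(\sqrt m\,\mu)-x\}_+$, and we may take $B=\mu^{-1/2}/(m\mu^2)$. The total error is $O(\sqrt\mu)$.
\end{proof}

\end{document}
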